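\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fh}{\mathfrak h}
\newcommand{\asl}{\widehat{\mathfrak{sl}}_2}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\Vir}{\operatorname{Vir}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ket}[1]{|#1\rangle}

\begin{document}
\title{Vertex algebroids with five-branes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
In this note we attach conformal vertex algebras to compact Calabi--Yau manifolds whose second Chern class is represented by submanifolds, and prove that their characters are mixed mock modular forms.

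Exact vertex algebroids on a complex manifold $X$ form a gerbe whose class is essentially $\ch_2(\cT_X)$ (\cite{GMS2}, \cite{B}). In \cite{B} the obstruction is removed by passing to the de Rham complex, which leads to the chiral de Rham complex. The theory on $X$ itself owes its interest to the Witten genus. If the gerbe is trivial and $X$ has a holomorphic volume form, the cohomology of chiral differential operators is a conformal vertex algebra, and its character is the Witten genus divided by a power of $\eta$ (\cite{GMS1}, \cite{W}, \cite{Ch}). However, by Yau's theorem a compact K\"ahler manifold with $c_1=c_2=0$ is finitely covered by a torus, so this character is zero. We know of no compact complex manifold for which it is not zero.

We let the vertex algebroid have simple poles, or \emph{five-branes}, of positive integer charges $k_i$ along transversal submanifolds $S_i$ of codimension two. On a Calabi--Yau $n$-fold this is possible exactly when $c_2=\sum k_i[S_i]$ (Proposition \ref{prop:exist}). Such data exist on all K3 surfaces and on all Calabi--Yau complete intersections in products of projective spaces. The direct image $\cD$ of the chiral differential operators on $X\setminus\bigcup S_i$ is then a sheaf of conformal vertex algebras on $X$. We show that its cohomology is finite-dimensional in each weight. Its normalized character has constant term $\chi(\cO_X)$, and an explicit non-holomorphic correction makes it modular of weight $n$ (Theorem \ref{thm:main}). The main step is local: the sections near a five-brane are counted by an Appell--Lerch sum (Theorem \ref{thm:local}).

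On a K3 surface we determine each cohomology group as a Virasoro module (Theorem \ref{thm:K3}). For $24$ points of charge one, $H^0$ and $H^2$ are the vacuum module of central charge $4$, and $H^1$ is the sum of Verma modules
\[
88\,M(1)\oplus 462\,M(2)\oplus 1540\,M(3)\oplus 4554\,M(4)\oplus\cdots .
\]
The character is $-H/\eta$, where $H$ is the mock modular form of Mathieu moonshine \cite{EOT}. Higher charges give the umbral forms of type $A$, and symplectic automorphisms give McKay--Thompson series.

These results were suggested by physics. The K3 surface with $24$ punctures appears in \cite{GJW}. Gaiotto and Johnson-Freyd conjectured that the index of a $(0,1)$ sigma model with cylindrical ends is mock modular, and argued that this example produces $H$ (\cite{GJ}, \cite[Section 2]{J}). Five-branes had been related to $H$ in \cite{HM}. Our theorems are a mathematical version of these predictions for five-brane targets of any dimension. The closest rigorous work is \cite{S2}, which obtains $H$ from the $N=4$ structure of the chiral de Rham complex. We do not compare our character with an analytic index, and we do not construct an action of $M_{24}$.

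\section{Chiral differential operators}
This section recalls material from \cite{GMS1}, \cite{GMS2} and \cite{B}. We work on a complex manifold $X$ of dimension $n$, in the analytic topology. Let $q=e^{2\pi i\tau}$, $\varphi=\prod_{l\ge1}(1-q^l)$ and $\eta=q^{1/24}\varphi$.

\subsection{}
A sheaf of \emph{chiral differential operators} (a CDO) is the enveloping vertex algebra $D=\bigoplus_{w\geq0}D_w$ of an exact vertex algebroid. For $a\in D_w$ we write $a_l=a_{(l+w-1)}$. In coordinates $x_1,\dots,x_n$ every CDO is locally isomorphic to the standard one,
\[
\cO_X\otimes\bbC[\beta_{i,-l},\,x_{i,-l}:\ l\ge1],\qquad [\beta_{i,l},x_{j,l'}]=\delta_{ij}\delta_{l+l',0}\ ,
\]
where $x_{i,0}=x_i$, $\beta_{i,0}=\partial/\partial x_i$, and positive modes kill $\cO_X$.

Isomorphisms of CDOs are the identity on $\cO_X$. The automorphisms are the closed two-forms, $\omega$ acting on $D_1$ by $v\mapsto v+\iota_{\pi(v)}\omega$, where $\pi$ is the anchor. The CDOs form an $\Omega_X^{2,cl}$-gerbe whose class is a universal multiple of $\ch_2(\cT_X)$. If $X$ is compact K\"ahler, the group $H^2(X,\Omega^{2,cl}_X)$ containing this class embeds in $H^4(X,\bbC)$.

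\subsection{Two filtrations}\label{ss:filt}
Two local trivializations of $D$ are related by formulas of the shape
\[
\tilde x_i=g_i(x),\qquad \tilde\beta_i=\sum_j a_{ij}(x)\beta_j+\sum_j b_{ij}(x)\partial x_j\ .
\]
Give the non-zero modes of $x_i$ degree $1$ and those of $\beta_i$ degree $-1$. The terms of lowest degree in $\tilde x_{i,-l}$ and $\tilde\beta_{i,-l}$ are the tensorial ones. Hence the monomials of degree $\ge p$ span a canonical subsheaf $F^pD$. This filtration is finite in each weight, and
\[
\gr D=\Theta_X:=\bigotimes_{l\geq1}\operatorname{Sym}_{q^l}(\cT_X\oplus\Omega^1_X)\ ,
\]
where $q$ records the weight and the $\cO_X$-module structure is induced by the operation $_{(-1)}$. Isomorphisms of CDOs induce the identity of $\Theta_X$.

The increasing filtration by the number of $\beta$'s is canonical as well. Its associated graded is the sheaf $\cJ_X$ of functions on formal curves $(x(\xi),p(\xi))$ in $T^*X$ which are polynomial in the Taylor coefficients other than $x(0)$. It is a vector bundle in each weight.

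\subsection{}\label{ss:conf}
A holomorphic volume form determines a global conformal vector $L$ of central charge $2n$. It is equal to $\sum\beta_i\partial x_i$ in any coordinates in which the form is $dx_1\cdots dx_n$ (\cite{Ch}, \cite{N}). If $c_1=0$, then
\begin{equation}\label{eq:W}
W(X):=\varphi^{2n}\Td(X)\ch\Theta_X=\exp\sum_{j\ge1}2G_{2j}\ch_{2j}(\cT_X)\ .
\end{equation}
Here $G_{2j}$ is the Eisenstein series, modular of weight $2j$ for $j\geq2$, and $G_2=-E_2/24$.

\section{Five-branes}
\subsection{The local model}
Let $k\in\bbC$. Take the standard CDO on $\{x_2\ne0\}\subset\bbC^2$, with generators $\beta_i$, and the one on $\{x_1\neq0\}$, with generators $\beta_i'$. Glue them by
\begin{equation}\label{eq:glue}
\beta_1'=\beta_1-k\frac{\partial x_2}{x_1x_2},\qquad \beta_2'=\beta_2+k\frac{\partial x_1}{x_1x_2}\ ,
\end{equation}
that is, by the closed form $-k\,d\log x_1\wedge d\log x_2$. We denote the resulting CDO on $\bbC^2\setminus0$ by $D^{(k)}$. It was considered in \cite{W} in connection with the Hopf surface.

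\subsection{The lattice description}\label{ss:lattice}
Let $\fh$ be the vector space with basis $u_1,u_2,\rho_1,\rho_2$ and symmetric form
\[
\langle u_i,u_j\rangle=0,\quad \langle u_i,\rho_j\rangle=\delta_{ij},\quad\langle\rho_i,\rho_i\rangle=1,\quad\langle\rho_1,\rho_2\rangle=k\ .
\]
Let $\pi_\nu$ be the Fock module of the Heisenberg algebra of $\fh$ with lowest vector $\ket\nu$. We identify $a\in\fh$ with $a_{-1}\ket0$. The vertex algebra $V=\bigoplus_{\nu\in\bbZ u_1+\bbZ u_2}\pi_\nu$ is the algebra of algebraic sections of $D^{(k)}$ over $(\bbC^*)^2$. Namely, $x_i=\ket{u_i}$ and
\begin{align*}
\beta_1&=(\rho_1)_{-1}\ket{-u_1},&\beta_2&=(\rho_2-ku_1)_{-1}\ket{-u_2},\\
\beta_1'&=(\rho_1-ku_2)_{-1}\ket{-u_1},&\beta_2'&=(\rho_2)_{-1}\ket{-u_2}.
\end{align*}
Each line consists of two commuting copies of the bosonization of \cite{FMS}, and the two lines are related by \eqref{eq:glue}.

For $\rho\in\fh$ of norm one, let $V(\rho)\subset V$ be the subalgebra generated by $\rho^\perp$, the vectors $\ket\nu$ with $\langle\rho,\nu\rangle\ge0$, and the vectors $\rho_{-1}\ket\nu$ with $\langle\rho,\nu\rangle=-1$. Then $V(\rho_i)$ consists of the sections which extend across $\{x_i=0\}\setminus0$.

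\subsection{CDOs with five-branes}
A \emph{configuration} in $X$ is a finite set of closed submanifolds $S_i$ of codimension two, with \emph{charges} $k_i\in\bbC$. We require that near any point the $S_i$ passing through it are given, in suitable coordinates, by $x_1=x_2=0$, $x_3=x_4=0$, and so on. Let $S=\bigcup S_i$ and let $j:U=X\setminus S\to X$ be the inclusion.

A \emph{CDO with five-branes} $(S_i,k_i)$ is a CDO $D$ on $U$ which, near each point of $S$ and in such coordinates, is isomorphic to the exterior product of the $D^{(k_i)}$ and the standard CDO in the remaining variables. We put $\cD=j_*D$ (the underived direct image). It is a sheaf of vertex algebras on $X$ with $\cD_0=\cO_X$.

\subsubsection{Proposition}\label{prop:exist}
\emph{Let $X$ be compact K\"ahler. A CDO with five-branes $(S_i,k_i)$ exists if and only if}
\begin{equation}\label{eq:anomaly}
\ch_2(\cT_X)+\sum k_i[S_i]=0\quad\text{in }H^4(X,\bbC)\ .
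\end{equation}
\emph{The group $H^1(X,\Omega_X^{2,cl})$ acts transitively on the isomorphism classes.}

\begin{proof}
By Hartogs' theorem $j_*\Omega_U^{2,cl}=\Omega_X^{2,cl}$. Hence $H^2_S(X,\Omega^{2,cl}_X)=H^0(X,R^1j_*\Omega^{2,cl}_U)$. A CDO on $U$ determines a lift of the class of the gerbe to this group. The exact sequence of local cohomology shows that every lift arises in this way, from a CDO which is unique up to the action of $H^1(X,\Omega_X^{2,cl})$.

The germ of the lift at a point of $S$ is the difference between the given CDO and one which extends across $S$. The \v Cech cocycle $d\log x_1\wedge d\log x_2$ represents the fundamental class of $\{x_1=x_2=0\}$, which does not depend on coordinates \cite{Bl}. Thus the CDOs with five-branes are those whose lift is $\sum k_i[S_i]$, up to a universal factor. They exist if and only if $c\cdot\ch_2(\cT_X)+\sum k_i[S_i]=0$, where $c$ is a universal constant.

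To find $c$, take $k=-1/2$ in \ref{ss:lattice} and put $\rho_3=-\rho_1-\rho_2$. The three $\rho_i$ have norm one and mutual products $-1/2$. As functionals on $\bbZ u_1+\bbZ u_2$ they are the rays of the fan of $\bbP^2$. The algebras $V(\rho_i)$ therefore define a CDO on $\bbP^2$ with five-branes of charge $-1/2$ at the three fixed points. Since $\int\ch_2(\cT_{\bbP^2})=3/2$, we get $c=1$.
\end{proof}

The argument also shows that the local isomorphism class of a CDO with five-branes depends only on the configuration.

\subsubsection{Example}\label{ex:cicy}
On a K3 surface \eqref{eq:anomaly} says that the charges add up to $24$. On a Calabi--Yau complete intersection of multidegrees $(d_{ai})$ in a product of projective spaces with hyperplane classes $h_i$,
\[
-\ch_2(\cT_X)=\sum_a\Big(\sum_i\binom{d_{ai}}2h_i^2+\sum_{i<j}d_{ai}d_{aj}h_ih_j\Big)\ .
\]
By Bertini's theorem, intersections of general pairs of hyperplanes give a solution of \eqref{eq:anomaly} with positive integer charges.

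\section{Sections over the punctured plane}
In this section $k\ge0$ is an integer and $m=k+1$. We compute the character of $K=K_k=V(\rho_1)\cap V(\rho_2)$, the algebra of algebraic sections of $D^{(k)}$.

\subsection{Screening operators}
The lattice spanned by the $u_i$ and $\rho_i$ is integral. Its vertex superalgebra is $\bigoplus_{i,j\in\bbZ}V^{i,j}$, where
\[
V^{i,j}=\bigoplus_{\alpha_1,\alpha_2\in\bbZ}\pi_{\alpha_1u_1+\alpha_2u_2+i\rho_1+j\rho_2},\qquad V^{0,0}=V\ .
\]
Let $Q_r=\ket{\rho_r}_{(0)}$, $r=1,2$. These are odd derivations of square zero, and they anticommute because $k\ge0$. Each is acyclic, since its anticommutator with $\ket{-\rho_r}_{(-1)}$ is $\pm1$. The kernel of $Q_r$ on $V$ is $V(\rho_r)$ (\cite{FMS}; see \cite[Section 7.2]{F}). In particular, the vertex operators of elements of $K$ commute with $Q_1$ and $Q_2$. Put
\[
K^{i,j}=V^{i,j}\cap\ker Q_1\cap\ker Q_2,\qquad M^{i,j}=K^{i,j}/Q_1Q_2V^{i-1,j-1}\ .
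\]

\subsubsection{Lemma}\label{lem:shift}
\emph{The $K$-module $M^{i,j}$ depends only on $i+j$, up to isomorphism.}

\begin{proof}
Let $Z^{i,j}=V^{i,j}\cap\ker Q_2=Q_2V^{i,j-1}$. Then $M^{i,j}=H^i(Z^{\bullet,j},Q_1)$. In the exact sequence of complexes $0\to Z^{\bullet,j}\to V^{\bullet,j}\to Z^{\bullet,j+1}\to0$ the middle term is acyclic. Hence $M^{i,j+1}\cong M^{i+1,j}$.
\end{proof}

We denote this module by $M_{i+j}$.

\subsection{Currents}
Realizations of $\asl$ commuting with two fermionic screenings are known (see \cite{FS}). Here are the formulas we need. Let $\delta=u_2-u_1$, $\rho_\pm=\rho_2\pm\rho_1$, and
\begin{gather*}
e=(\rho_1)_{-1}\ket\delta,\qquad f=(\rho_2)_{-1}\ket{-\delta},\\
h=(k-1)\delta+\rho_-,\qquad J=\rho_+-m(u_1+u_2)\ .
\end{gather*}

\subsubsection{Lemma}
\emph{These vectors and $L$ lie in $K$. The vectors $e,h,f$ generate $\asl$ at level $k-1$, they commute with $J$, $\langle J,J\rangle=-2m$, and}
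\begin{equation}\label{eq:sug}
L=\frac1{2m}\Big(\frac12h^2+e_{(-1)}f+f_{(-1)}e\Big)-\frac{J^2}{4m}+\frac{\partial J}{2m}\ .
\end{equation}

\begin{proof}
We have $e=x_2\beta_1=x_2\beta_1'+kx_1^{-1}\partial x_2$, so $e\in K$, and $f\in K$ by symmetry. Likewise $L=\sum\beta_i\partial x_i=\sum\beta_i'\partial x_i\in K$. The vectors $h$ and $J$ are orthogonal to $\rho_1$ and $\rho_2$, so they lie in $K$. Also $\langle h,\delta\rangle=2$ and $\langle J,\delta\rangle=0$.

Put $\rho_1(\xi)=\sum_{l\ge1}(\rho_1)_{-l}\xi^{l-1}$. The formula for lattice vertex operators gives
\[
Y(e,\xi)f=\Big(\frac{k-1}{\xi^2}+\frac{\rho_2-\rho_1(\xi)}{\xi}+\rho_1(\xi)\rho_2\Big)\exp\Big(\sum_{l\ge1}\frac{\delta_{-l}\xi^l}{l}\Big)\ket0\ ,
\]
and shows that $Y(e,\xi)e$ is regular. Together with the symmetric statements this gives the relations of $\asl$. The constant terms give
\[
\tfrac12h^2+e_{(-1)}f+f_{(-1)}e=m\big(\tfrac{k-1}2\delta^2+\delta\rho_-\big)+\tfrac12\rho_+^2-\partial\rho_+\ .
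\]
On the other hand, bosonization expresses $L$ as the standard conformal vector of $\fh$ minus $\frac12\partial(u_1+u_2)$. The plane spanned by $\delta,\rho_-$ and the lines spanned by $\rho_+$ and $J$ are mutually orthogonal. Hence
\[
L=\tfrac{k-1}4\delta^2+\tfrac12\delta\rho_-+\tfrac1{4m}(\rho_+^2-J^2)-\tfrac12\partial(u_1+u_2)\ ,
\]
and \eqref{eq:sug} follows.
\end{proof}

\subsection{Weights}
On the summand of $V^{i,j}$ labelled by $\alpha_1,\alpha_2$ the operators $J_0$ and $h_0$ act by $\lambda=\alpha_1+\alpha_2$ and $\mu=\alpha_2-\alpha_1$. Put $s=i+j$ and $d=j-i$. The lowest eigenvalue of $L_0$ on this summand is
\begin{equation}\label{eq:wt}
\begin{split}
&\alpha_1i+\alpha_2j+\frac{i(i+1)}2+\frac{j(j+1)}2+kij\\
&\qquad=\frac{(ms+\lambda+1)^2-(\lambda+1)^2}{4m}+\frac{\mu d}2-\frac{(k-1)d^2}4\ .
\end{split}
\end{equation}
An additional subscript $\lambda$ will denote the eigenspace of $J_0$.

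\subsubsection{Lemma}\label{lem:van}
\emph{$M_{s,\lambda}=0$ if $\lambda\ge-1$ and $s\ge1$, and also if $\lambda\le-2$ and $s\le0$.}

\begin{proof}
Suppose that $M=M_{s,\lambda}\ne0$. Put $\ell=ms+\lambda+1$ and $\Delta=L_0+(\lambda+1)^2/4m$. By Lemma \ref{lem:shift}, $M$ is a subquotient of \emph{every} $V^{i,j}$ with $i+j=s$. So each joint eigenvalue $(\mu,\Delta)$ on $M$ has finite multiplicity and satisfies
\begin{equation}\label{eq:ineq}
\Delta\ \ge\ \frac{\ell^2}{4m}+\frac{\mu d}2-\frac{(k-1)d^2}4\qquad\text{for all }d\equiv s\bmod2\ .
\end{equation}
Using two opposite non-zero values of $d$ we see that $\Delta$ is bounded below and has finite-dimensional eigenspaces. The lowest one is killed by the positive modes of $e,h,f,J$. It contains a vector $v\neq0$ with $e_0v=0$ and $h_0v=\mu v$, $\mu\ge0$. By \eqref{eq:sug},
\[
L_0v=\frac{\mu(\mu+2)-\lambda(\lambda+2)}{4m}\,v,\qquad \Delta v=\frac{(\mu+1)^2}{4m}\,v\ .
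\]
The operator $e_{-1}^N$ raises $\mu$ by $2N$ and $\Delta$ by $N$. So \eqref{eq:ineq} with $d=2$ or $3$ forces $e_{-1}^Nv=0$ for large $N$. Hence $\mu\le k-1$, that is, $v$ has a dominant integral weight.

If $s$ is even, \eqref{eq:ineq} with $d=0$ reads $\ell^2\le(\mu+1)^2$. If $s$ is odd, \eqref{eq:ineq} with $d=1$ reads $\ell^2\le(m-\mu-1)^2$. In both cases $|ms+\lambda+1|<m$. This proves the lemma for $s\ne0$.

Let $s=0$. Then $M$ is a subquotient of $V(\rho_1)_\lambda$. The trace of $z^{h_0}q^{L_0}$ on the latter is
\begin{equation}\label{eq:wak}
\frac{z^\lambda+z^{\lambda-2}+z^{\lambda-4}+\cdots}{P},\qquad P=\varphi^2\prod_{l\ge1}(1-z^2q^l)(1-z^{-2}q^l)\ ,
\end{equation}
as one sees from the generators $x_1,x_2^{\pm1},\beta_1,\beta_2$. Split off the Fock module of $J$. What remains is an $\asl$-module with the character of the Verma module of highest weight $\lambda$, and hence with the same simple constituents. The level is not critical, so by \cite[Theorem 2]{KK} their highest weights lie below $\lambda$ in its orbit under the dot action of the affine Weyl group. The weight of $v$ is among them. A dominant integral weight is the largest in its orbit, so $\lambda=\mu\ge0$.
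\end{proof}

\subsection{The character}
Let $\ch K_k$ be the trace of $t^{J_0}z^{h_0}q^{L_0}$ on $K_k$. Thus $x_1$ and $x_2$ have characters $t/z$ and $tz$. Consider the Appell--Lerch sums
\[
f_m(z,t)=\sum_{l\in\bbZ}\frac{q^{ml^2}z^{2ml}}{1-tzq^l},\qquad A_m=f_m(z,t)-f_m(z^{-1},t)\ ,
\]
expanded in the domain $|q|<|tz^{\pm1}|<1$. Sums of this shape occur in the characters of affine Lie superalgebras \cite{KW}.

\subsubsection{Theorem}\label{thm:local}
\[
\ch K_k=\frac{A_{k+1}}{t\,(z-z^{-1})\,P}\ .
\]

\begin{proof}
Fix $\lambda$, and write $[\ \cdot\ ]$ for the trace of $z^{h_0}q^{L_0}$ on the $\lambda$-eigenspace. Let $N_r$ be the kernel of $Q_r$ on $V^{l,l}$. The map $Q_1Q_2:V^{l,l}\to K^{l+1,l+1}$ has cokernel $M_{2l+2}$. Its kernel contains $N_1+N_2$, and $Q_2$ identifies the quotient with $M^{l,l+1}=M_{2l+1}$. Therefore
\begin{equation}\label{eq:rec}
[K^{l,l}]-[K^{l+1,l+1}]=c_l+[M_{2l+1}]-[M_{2l+2}],
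\end{equation}
where $c_l=[N_1]+[N_2]-[V^{l,l}]$.

For $l=0$, $[N_1]$ is \eqref{eq:wak}, $[N_2]$ is its image under $z\mapsto z^{-1}$, and $[V]=\sum_{\mu\equiv\lambda}z^\mu/\varphi^4=\sum_{\mu\equiv\lambda}z^\mu/P$. So $c_0=\chi_\lambda/P$, where $\chi_\lambda=(z^{\lambda+1}-z^{-\lambda-1})/(z-z^{-1})$.

In general $[N_1]=\sum_{i\ge0}(-1)^i[V^{l+i,l}]$, and similarly for $N_2$. By \eqref{eq:wt}, adding $l$ to $i$ and $j$ has the same effect as adding $ml$ to $\alpha_1$ and $\alpha_2$ and raising the weight by $ml^2+(\lambda+1)l$. Hence
\[
c_l=q^{ml^2+(\lambda+1)l}\chi_{\lambda+2ml}/P\ .
\]

The lowest weight of $V^{l,l}_\lambda$ tends to infinity as $l\to\pm\infty$. We may therefore sum \eqref{eq:rec} in either direction. By Lemma \ref{lem:van}, $[K]=\sum_{l\ge0}c_l$ if $\lambda\ge-1$, and $[K]=-\sum_{l<0}c_l$ if $\lambda\le-2$. With $\nu=\lambda+1$ this says that
\begin{equation}\label{eq:cone}
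tP\ch K_k=\Big(\sum_{l,\nu\ge0}-\sum_{l,\nu<0}\Big)t^\nu q^{ml^2+\nu l}\,\frac{z^{\nu+2ml}-z^{-\nu-2ml}}{z-z^{-1}}\ .
\end{equation}
It remains to sum the geometric series in $\nu$.
\end{proof}

\subsubsection{Corollary}\label{cor:poly}
\emph{The coefficient of each power of $q$ in $\ch K_0-\ch K_k$ is a Laurent polynomial in $t$ and $z$.}

\begin{proof}
The terms of \eqref{eq:cone} with $l=0$ do not depend on $m$. Only finitely many other terms contribute to a given power of $q$.
\end{proof}

\section{The mock modular Witten genus}
From now on $X$ is compact and $D$ is a CDO with five-branes of positive integer charges.

\subsection{The Riemann--Roch formula}
Substitute $t/z=e^{-y_1}$ and $tz=e^{-y_2}$, and let
\[
\Psi_k=\ch K_k/\ch K_0=A_{k+1}/A_1\ .
\]
Since $K_0$ is the standard CDO of the plane,
\begin{equation}\label{eq:K0}
\ch K_0=\prod_{r=1,2}\ \frac1{1-e^{-y_r}}\prod_{l\ge1}\frac1{(1-q^le^{y_r})(1-q^le^{-y_r})}\ .
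\end{equation}
By Corollary \ref{cor:poly}, $\Psi_k$ is a symmetric power series of the form $1+y_1y_2\,g(y_1,y_2)$. For any series $\Psi$ of this form put
\[
\Psi\langle S_i\rangle=1+\iota_*g(N_i)\in H^\bullet(X)\ .
\]
Here $\iota$ is the inclusion of $S_i$, and $y_1,y_2$ are the Chern roots of its normal bundle $N_i$. By the self-intersection formula the map $\Psi\mapsto\Psi\langle S_i\rangle$ is multiplicative, and it sends $\exp(cy_1y_2)$ to $\exp(c[S_i])$.

\subsubsection{Proposition}\label{prop:RR}
\emph{Each sheaf $\gr\cD_w$ is coherent. The spaces $H^p(X,\cD_w)$ are finite-dimensional, and}
\[
\sum_w\chi(X,\cD_w)\,q^w=\int_X\Td(X)\ch\Theta_X\prod_i\Psi_{k_i}\langle S_i\rangle\ .
\]

\begin{proof}
Filter $\cD$ by the $j_*F^pD$. By Hartogs' theorem $\gr\cD$ is an $\cO_X$-submodule of $\Theta_X$. In the same way $\gr K_k$ is a $\bbC[x_1,x_2]$-submodule of $\gr K_0$. By Corollary \ref{cor:poly} it has finite codimension in each weight. The quotient is stable under the torus, so it is supported at the origin.

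Consider a coordinate polydisc centered at a point which lies exactly on $S_1,\dots,S_r$. We claim that at this point $\gr\cD$ is generated by
\begin{equation}\label{eq:tensor}
\gr K_{k_1}\otimes\cdots\otimes\gr K_{k_r}\otimes\gr K'\ ,
\end{equation}
where $K'$ is the polynomial standard CDO in the remaining variables. Indeed, the compact torus acts on the sections of $F^p\cD_w$ over the polydisc. Its eigenvectors have Laurent monomials as coefficients, so they lie in $K_{k_1}\otimes\cdots\otimes K_{k_r}\otimes K'$. The symbol of any section is the sum of the symbols of its Fourier components. It therefore lies in the closure of the submodule generated by \eqref{eq:tensor} for the topology of the maximal ideal. That submodule is closed by Krull's theorem, which proves the claim. The same description holds at nearby points, so $\gr\cD_w$ is coherent. Finite-dimensionality follows.

Let $\cG_i\subset\Theta_X$ be the subsheaf obtained in this way from a locally defined CDO with the single five-brane $(S_i,k_i)$. It does not depend on choices, because such CDOs are locally isomorphic and isomorphisms act trivially on $\Theta_X$. For a set $I$ of indices put $\cC_I=\Theta_X/\sum_{i\in I}\cG_i$. This sheaf is supported on $S_I=\bigcap_{i\in I}S_i$. The complex
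\[
\Theta_X\to\bigoplus_{|I|=1}\cC_I\to\bigoplus_{|I|=2}\cC_I\to\cdots
\]
is a resolution of $\gr\cD$, since locally it comes from the tensor product of the complexes $\gr K_0\to\gr K_0/\gr K_{k_i}$.

The sheaf $\cC_I$ is natural for local biholomorphisms which preserve each $S_i$, $i\in I$. Filter it by the powers of the ideal of $S_I$. The quotients are vector bundles on $S_I$, associated with algebraic representations of a group of jets of such biholomorphisms. The reductive quotient of this group is $GL_2^{\,I}\times GL_{n-2|I|}$, and the Chern character of an associated bundle depends only on the character of the diagonal torus. By \eqref{eq:tensor} and the Riemann--Roch theorem on $S_I$,
\begin{align*}
\chi(X,\cC_I)&=\int_{S_I}\Td(S_I)\ch\Theta_{S_I}\prod_{i\in I}(\ch K_0-\ch K_{k_i})(N_i)\\
&=\int_{S_I}\Td(X)\ch\Theta_X\prod_{i\in I}\frac{1-\Psi_{k_i}}{y_1y_2}(N_i)\ .
\end{align*}
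The second equality uses \eqref{eq:K0}. By transversality the last integral is $\int_X\Td(X)\ch\Theta_X\prod_{i\in I}(1-\Psi_{k_i}\langle S_i\rangle)$. Now take the alternating sum over $I$.
\end{proof}

\subsection{The completion}
Write $z=e^{2\pi i\zeta}$ and $t=e^{-2\pi iv}$, so that $4\pi i\zeta=y_1-y_2$ and $4\pi iv=y_1+y_2$. For $l\in\bbZ/2m$ let $\theta_{m,l}(\zeta)=\sum_{\nu\equiv l}q^{\nu^2/4m}z^\nu$ and
\[
R_{m,l}(v)=\sum_{\nu\equiv l}\Big\{\operatorname{sgn}(\nu+\tfrac12)-\operatorname{erf}\Big(\big(\nu+2m\tfrac{\im v}{\im\tau}\big)\sqrt{\tfrac{\pi\im\tau}m}\,\Big)\Big\}q^{-\nu^2/4m}t^\nu\ .
\]
We use the following theorem of Zwegers \cite[Chapter 3]{Z}. The function $\hat f_m=f_m-\frac12\sum_lR_{m,l}\theta_{m,l}$ satisfies
\begin{equation}\label{eq:Z}
\hat f_m\Big(\frac\zeta{c\tau+d},\frac v{c\tau+d};\gamma\tau\Big)=(c\tau+d)\exp\Big(\frac{2\pi imc(\zeta^2-v^2)}{c\tau+d}\Big)\hat f_m(\zeta,v;\tau)
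\end{equation}
for all $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\bbZ)$. Put
\begin{equation}\label{eq:hat}
\widehat\Psi_k=\Psi_k-\frac12\sum_{l\in\bbZ/2m}R_{m,l}(v)\,\frac{\theta_{m,l}(\zeta)-\theta_{m,l}(-\zeta)}{A_1},\qquad m=k+1\ .
\end{equation}
We have $A_1=t(z-z^{-1})P\ch K_0$. By \eqref{eq:K0}, each fraction in \eqref{eq:hat} is holomorphic near $y=0$, symmetric, and divisible by $y_1y_2$. We identify $\widehat\Psi_k$ with the part of its Taylor series at $y=0$ which does not involve $\bar y_1,\bar y_2$. Then $\widehat\Psi_k\langle S_i\rangle$ is defined.

\subsubsection{Theorem}\label{thm:main}
\emph{Let $X$ be a compact K\"ahler $n$-fold with a holomorphic volume form. Let $(S_i,k_i)$ be a configuration with positive integer charges such that $c_2(X)=\sum k_i[S_i]$. Then CDOs with these five-branes exist. For each of them $H^\bullet(X,\cD)$ is a conformal vertex superalgebra of central charge $2n$ with finite-dimensional weight spaces. Its normalized character is}
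\[
\Phi:=\varphi^{2n}\sum_w\chi(X,\cD_w)\,q^w=\int_XW(X)\prod_i\Psi_{k_i}\langle S_i\rangle\ \in\ \chi(\cO_X)+q\bbZ[[q]]\ ,
\]
\emph{and the completion}
\[
\widehat\Phi=\int_XW(X)\prod_i\widehat\Psi_{k_i}\langle S_i\rangle
\]
\emph{satisfies $\widehat\Phi(\gamma\tau)=(c\tau+d)^n\widehat\Phi(\tau)$ for all $\gamma\in SL_2(\bbZ)$.}

\begin{proof}
By \ref{ss:conf} the conformal vector is a section of $D$ on $U$, hence of $\cD$ on $X$. So all assertions but the last follow from Propositions \ref{prop:exist} and \ref{prop:RR}.

The functions $\theta_{1,l}$ are even, so $A_1=\hat f_1(\zeta)-\hat f_1(-\zeta)$. Thus
\[
\widehat\Psi_k=\frac{\hat f_{k+1}(\zeta)-\hat f_{k+1}(-\zeta)}{\hat f_1(\zeta)-\hat f_1(-\zeta)}\ .
\]
We have $\zeta^2-v^2=y_1y_2/4\pi^2$. By \eqref{eq:Z}, the substitution $(y,\tau)\mapsto(y/(c\tau+d),\gamma\tau)$ multiplies $\widehat\Psi_k$ by $\exp\big(-\frac{kcy_1y_2}{2\pi i(c\tau+d)}\big)$. This law passes to the holomorphic part of the Taylor series. Since $E_2(\gamma\tau)=(c\tau+d)^2E_2(\tau)+\frac{12c(c\tau+d)}{2\pi i}$, the series
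\[
\Xi_k=\exp(kE_2\,y_1y_2/12)\,\widehat\Psi_k
\]
is invariant. In other words, its component of degree $r$ has weight $r$.

By \eqref{eq:anomaly} the factor of \eqref{eq:W} with $j=1$ is $\prod_i\exp(k_iE_2[S_i]/12)$. Hence
\[
\widehat\Phi=\int_X\exp\Big(\sum_{j\ge2}2G_{2j}\ch_{2j}(\cT_X)\Big)\prod_i\Xi_{k_i}\langle S_i\rangle\ .
\]
In every factor the component in $H^{2r}(X)$ is modular of weight $r$.
\end{proof}

\subsubsection{Remark}
The terms of \eqref{eq:hat} with $l=0,m$ vanish. In the others the coefficient of each power of $q$ decays exponentially as $\im\tau\to\infty$. So $\Phi$ is the holomorphic part of $\widehat\Phi$. It is a mixed mock modular form, possibly of higher depth when the $S_i$ meet. By the Weyl--Kac formula, the fractions in \eqref{eq:hat} with $0<l<m$ are, up to a common factor, the integrable characters of $\asl$ at level $k-1$.

For the complete intersections of Example \ref{ex:cicy} which have even dimension and holonomy $SU(n)$, we have $\Phi=2+O(q)$. Thus the character is non-zero in examples of every even dimension.

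\section{Five-branes on K3 surfaces}
Let $X$ be a K3 surface and $S$ a finite set of points with positive integer charges $k_i$ adding up to $24$. Since $H^1(X,\Omega_X^2)=0$, the sheaf $\cD$ is unique up to isomorphism.

\subsection{The character}
For $m\geq1$ let
\[
F_m=\sum_{0<s<ml}s\,q^{ls}-\sum_{0<ml<s}ml\,q^{ls},\qquad\vartheta_{m,r}=\sum_{\nu\equiv r\ (2m)}\nu\,q^{\nu^2/4m}\ .
\]
If $m-1$ divides $24$, let $(H^{(m)}_r)_{0<r<m}$ be the umbral form of the Niemeier root system $A_{m-1}^{24/(m-1)}$ \cite{CDH}. It is a vector-valued mock modular form of weight $1/2$ for $SL_2(\bbZ)$. Its shadow is a non-zero multiple of $(\vartheta_{m,r})$, and $H_r^{(m)}=-2\delta_{r,1}q^{-1/4m}+O(1)$. For $m=2$ we have $\vartheta_{2,1}=\eta^3$, and $H_1^{(2)}$ is the series of \cite{EOT},
\[
H=q^{-1/8}(-2+90q+462q^2+1540q^3+4554q^4+\cdots)\ .
\]

\subsubsection{Proposition}\label{prop:umbral}
\emph{$\Phi=2E_2-2\sum_iF_{k_i+1}$. If all charges equal $m-1$, then $\Phi=-\sum_{0<r<m}H_r^{(m)}\vartheta_{m,r}$. In particular, $\Phi=-\eta^3H$ for $24$ points of charge one.}

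\begin{proof}
At $t=z=1$ the terms of \eqref{eq:cone} with $l\ne0$ add up to
\[
\Big(\sum_{0<ml\le s}+\sum_{0<ml<s}\Big)(s+ml)\,q^{ls}\ .
\]
For $m=1$ this is $2\sum_{l,s>0}sq^{ls}$. Subtracting, we find
\begin{equation}\label{eq:F}
\varphi^4(\ch K_0-\ch K_{m-1})|_{t=z=1}=2F_m\ .
\end{equation}
Since $\int_XW(X)=2E_2$, the first formula follows.

If all charges equal $m-1$, then \eqref{eq:hat} shows that $\widehat\Phi-\Phi$ is a multiple of $\sum_{0<r<m}R_{m,r}(0)\vartheta_{m,r}$. Up to a common constant, $R_{m,r}(0)$ is the non-holomorphic Eichler integral of $\vartheta_{m,r}$. So for some $c$ the series $\Phi+c\sum H^{(m)}_r\vartheta_{m,r}$ is a holomorphic modular form of weight $2$ for $SL_2(\bbZ)$, and hence zero. The constant terms give $c=1$.
\end{proof}

\subsection{The cohomology}
Let $\Vir$ be the vacuum module and $M(h)$ the Verma module of the Virasoro algebra at central charge $4$. By the Kac determinant formula, $\Vir$ is simple and so is $M(h)$ for $h>0$. The first lemma below follows an idea of Song \cite{S1}. The second is an analogue of the duality of \cite{MS}.

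\subsubsection{Lemma}\label{lem:H0}
\emph{$H^0(X,\cD)=\Vir$.}

\begin{proof}
The vector $L$ gives an embedding of $\Vir$. By \ref{ss:filt} and Hartogs' theorem, $\dim H^0(U,D_w)\le\dim H^0(X,\cJ_{X,w})$. So it suffices to bound the right side by $\dim\Vir_w$.

The bundle $\cJ_{X,w}$ is associated with a representation $E$ of the group of volume-preserving formal coordinate changes. Grade $E=\bigoplus E^r$ by the degree in $x$ minus the degree in $p$. Each $E^r$ is an $SL_2$-module. The divergence-free quadratic vector fields form the irreducible module $\operatorname{Sym}^3\bbC^2$, and they map $E^r$ to $E^{r+1}$.

We have $H^0(X,\operatorname{Sym}^j\cT_X)=0$ for $j>0$ \cite{Ko}. So the leading term of a global section is an $SL_2$-invariant vector $\sigma\in E^r$. The obstruction to lifting $\sigma$ one step is the image of the Atiyah class in $H^1(X,\operatorname{Sym}^3\cT_X)$ under the equivariant map
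\[
\operatorname{Sym}^3\bbC^2\to E^{r+1},\qquad a\mapsto a\sigma\ .
\]
This map is zero or split injective. The Atiyah class is non-zero because $c_2\ne0$, so the map is zero. Quadratic and cubic Hamiltonians generate all polynomial Hamiltonians of order at least two. Hence $\sigma$ is invariant under the whole group.

Regard $\sigma$ as a function of a formal curve $(x(\xi),p(\xi))$ with $x(0)=0$. The series $\ell(\xi)=p(\xi)\cdot x'(\xi)$ is invariant. Suppose that $\ell(0)\ne0$. A volume-preserving coordinate change makes $x(\xi)=(\xi,0)$. The flow of the Hamiltonian $g(x_1)x_2^2/2$ fixes this curve and changes $p_2$ by $\pm g(\xi)p_1(\xi)$. So we can also arrange that $p=(\ell,0)$. It follows that $\sigma$ is a polynomial in the Taylor coefficients of $\ell$. These have weights $2,3,4,\dots$, which gives the required bound.
\end{proof}

\subsubsection{Lemma}\label{lem:H2}
\emph{$H^2(X,\cD)\cong\Vir$.}

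\begin{proof}
Since $S$ is finite, $H^2(X,\cD_w)=H^2_c(U,D_w)$. The transition maps of $D_w$ are holomorphic differential operators, so $D_w$ has a Dolbeault resolution $\mathcal A^{0,\bullet}(D_w)$.

In coordinates adapted to the volume form $\Omega$, let $(\ ,\ )$ be the non-degenerate form on $\bbC[\beta_{i,-l},x_{i,-l}]$ with $(1,1)=1$, $x_{i,l}^\dagger=x_{i,-l}$ and $\beta_{i,l}^\dagger=-\beta_{i,-l}$. Pair compactly supported sections of $\mathcal A^{0,2}(D)$ with sections of $\mathcal A^{0,0}(D)$ by $\int(\ ,\ )\wedge\Omega$. For a function $g$ and a section $a$ of weight one,
\[
g_l^\dagger=g_{-l},\qquad a_l^\dagger=-a_{-l}-(L_1a)_{-l},\qquad L_l^\dagger=L_{-l}\ .
\]
It is enough to check the second rule for $a=g\,\partial x_i$, where $L_1a=0$, and for $a=\beta_{i,-1}g$, where $L_1a=\partial g/\partial x_i$ comes from reordering $\beta_{i,0}$. These rules determine the pairing from its values in weight zero, and they refer only to $L$. So the pairing does not depend on the trivialization.

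We now argue as in Serre duality. A continuous functional on $\mathcal A^{0,2}_c(U,D_w)$ which kills the image of $\bar\partial$ is given by a $\bar\partial$-closed distribution section of $D_w$, that is, by an element of $H^0(U,D_w)$. The image of $\bar\partial$ has finite codimension by Proposition \ref{prop:RR}, so it is closed by the open mapping theorem for LF-spaces. Hence $H^2(X,\cD)$ is the contragredient of $H^0(X,\cD)=\Vir$, which is simple and therefore self-dual.
\end{proof}

\subsubsection{Theorem}\label{thm:K3}
\emph{As Virasoro modules, $H^0(X,\cD)\cong H^2(X,\cD)\cong\Vir$ and $H^1(X,\cD)\cong\bigoplus_{h\ge1}M(h)^{\oplus a_h}$, where}
\[
\sum a_hq^h=2-2q-\Phi/\varphi^3\ .
\]
\emph{For $24$ points of charge one this series is}
\[
2-2q+q^{1/8}H=88q+462q^2+1540q^3+4554q^4+\cdots\ .
\]

\begin{proof}
In view of Lemmas \ref{lem:H0} and \ref{lem:H2} it remains to treat $H^1$. Its weights are positive because $H^1(X,\cO_X)=0$. Let $A$ be its lowest weight space, of weight $h$. There are canonical maps $A\otimes M(h)\to H^1\to A\otimes M(h)^\vee$. Their composition is an isomorphism, since $M(h)$ is simple. So $A\otimes M(h)$ splits off, and by induction $H^1$ is a sum of Verma modules. Comparing characters gives
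\[
\frac{\Phi}{\varphi^4}=\frac{2(1-q)}\varphi-\frac{\sum a_hq^h}\varphi\ .
\]
The last assertion follows from Proposition \ref{prop:umbral}.
\end{proof}

\subsection{Symplectic automorphisms}
Let $g\ne1$ be a symplectic automorphism of $X$ of finite order, with $\chi_g$ fixed points. Write its twined elliptic genus as $\frac{\chi_g}{12}\phi_{0,1}+T_g\phi_{-2,1}$, in terms of the standard weak Jacobi forms. The corresponding McKay--Thompson series of Mathieu moonshine is $H_g=\frac{\chi_g}{24}H-T_g/\eta^3$ \cite{C}.

Let $S$ be a $g$-stable set of $24$ points of charge one which contains the fixed points. One may take the points with non-trivial stabilizer, of which there are at most $12$, and add free orbits. By uniqueness $g$ lifts to $\cD$, and any lift preserves $L$.

\subsubsection{Corollary}
\emph{The graded trace of $g$ on the Virasoro primary vectors of $H^1(X,\cD)$ is $2-2q+q^{1/8}H_g$.}

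\begin{proof}
Let $z_p^{\pm1}$ be the eigenvalues of $g$ at a fixed point $p$. Let $\wp=\phi_{0,1}/12\phi_{-2,1}$ be the Weierstrass function, so that $\wp(e^x)=x^{-2}+O(x^2)$. By the holomorphic Lefschetz formula, $p$ contributes $\phi_{-2,1}\cdot(\wp-\wp(z_p))$ to the elliptic genus. Hence $T_g=-\sum_p\wp(z_p)$. The same formula, applied to $\gr\cD\subset\Theta_X$, shows that the supertrace of $gq^{L_0}$ on $H^\bullet(X,\cD)$ is $\sum_p\ch K_1|_{z=z_p,\,t=1}$.

At $t=1$ the functions $A_2$ and $(z-z^{-1})P$ are odd in $\zeta$, and both are multiplied by $q^{-2}z^{-4}$ under $z\mapsto qz$. So $A_2$ vanishes at the non-zero half-periods. By Theorem \ref{thm:local}, $\varphi^4\ch K_1$ is then an elliptic function whose only pole is at $z=1$. By \eqref{eq:K0} and \eqref{eq:F} its expansion at $z=e^x$ is
\[
-x^{-2}+\tfrac1{12}E_2-2F_2+O(x^2)\ .
\]
Thus $\varphi^4\ch K_1=-\wp(z)-\eta^3H/24$, and the supertrace equals $-\eta^3H_g/\varphi^4$. The automorphism $g$ acts trivially on $H^0$ and $H^2$, since it does so in weight zero. We conclude as in Theorem \ref{thm:K3}.
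\end{proof}

\begin{thebibliography}{GMS2}
\bibitem[Bl]{Bl} S.~Bloch, Semi-regularity and de Rham cohomology, Invent. Math. 17 (1972).
\bibitem[B]{B} P.~Bressler, Vertex algebroids I, preprint, 2002.
\bibitem[C]{C} M.~Cheng, K3 surfaces, $N=4$ dyons, and the Mathieu group $M_{24}$, Commun. Number Theory Phys. 4 (2010).
\bibitem[CDH]{CDH} M.~Cheng, J.~Duncan, J.~Harvey, Umbral moonshine and the Niemeier lattices, Res. Math. Sci. 1 (2014).
\bibitem[Ch]{Ch} P.~Cheung, The Witten genus and vertex algebras, arXiv:0811.1418.
\bibitem[EOT]{EOT} T.~Eguchi, H.~Ooguri, Y.~Tachikawa, Notes on the K3 surface and the Mathieu group $M_{24}$, Exp. Math. 20 (2011).
\bibitem[FS]{FS} B.~Feigin, A.~Semikhatov, $W_n^{(2)}$ algebras, Nuclear Phys. B 698 (2004).
\bibitem[F]{F} E.~Frenkel, Langlands correspondence for loop groups, Cambridge Univ. Press, 2007.
\bibitem[FMS]{FMS} D.~Friedan, E.~Martinec, S.~Shenker, Conformal invariance, supersymmetry and string theory, Nuclear Phys. B 271 (1986).
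\bibitem[GJ]{GJ} D.~Gaiotto, T.~Johnson-Freyd, Mock modularity and a secondary elliptic genus, arXiv:1904.05788.
\bibitem[GJW]{GJW} D.~Gaiotto, T.~Johnson-Freyd, E.~Witten, A note on some minimally supersymmetric models in two dimensions, arXiv:1902.10249.
\bibitem[GMS1]{GMS1} V.~Gorbounov, F.~Malikov, V.~Schechtman, Gerbes of chiral differential operators, Math. Res. Lett. 7 (2000).
\bibitem[GMS2]{GMS2} V.~Gorbounov, F.~Malikov, V.~Schechtman, Gerbes of chiral differential operators II, Invent. Math. 155 (2004).
\bibitem[HM]{HM} J.~Harvey, S.~Murthy, Moonshine in fivebrane spacetimes, arXiv:1307.7717.
\bibitem[J]{J} T.~Johnson-Freyd, Topological Mathieu moonshine, arXiv:2006.02922.
\bibitem[KK]{KK} V.~Kac, D.~Kazhdan, Structure of representations with highest weight of infinite-dimensional Lie algebras, Adv. Math. 34 (1979).
\bibitem[KW]{KW} V.~Kac, M.~Wakimoto, Integrable highest weight modules over affine superalgebras and Appell's function, Comm. Math. Phys. 215 (2001).
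\bibitem[Ko]{Ko} S.~Kobayashi, The first Chern class and holomorphic symmetric tensor fields, J. Math. Soc. Japan 32 (1980).
\bibitem[MS]{MS} F.~Malikov, V.~Schechtman, Chiral Poincar\'e duality, Math. Res. Lett. 6 (1999).
\bibitem[N]{N} N.~Nekrasov, Lectures on curved beta-gamma system, pure spinors, and anomalies, arXiv:hep-th/0511008.
\bibitem[S1]{S1} B.~Song, The global sections of chiral de Rham complexes on compact Ricci-flat K\"ahler manifolds, Comm. Math. Phys. 382 (2021).
\bibitem[S2]{S2} B.~Song, Chiral Hodge cohomology and Mathieu moonshine, arXiv:1705.04060.
\bibitem[W]{W} E.~Witten, Two-dimensional models with $(0,2)$ supersymmetry: perturbative aspects, Adv. Theor. Math. Phys. 11 (2007).
\bibitem[Z]{Z} S.~Zwegers, Mock theta functions, thesis, Utrecht, 2002, arXiv:0807.4834.
\end{thebibliography}
\end{document}
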